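\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dA}{\,\mathrm{dA}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{The postcritical set of a quadratic polynomial has zero area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a measurable forward invariant subset of the Julia set of $z^d+c$
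has zero area if the polynomial is injective on it. For an infinitely
renormalizable polynomial $z^d+c$, of any combinatorics, it follows that the
intersection of the entire cycles of little filled-in Julia sets has zero area.
This settles the remaining case of the conjecture that the postcritical set of
every quadratic polynomial has zero area.
\end{abstract}

\section{Introduction}

In September this year Ye \cite{Ye} reproved Sullivan's no-wandering domains
theorem \cite{Su} by observing that a critical value costs only a bounded amount
of hyperbolic area. Prochorov, Rempe and Waterman \cite{PRW} soon localized the
argument. Petersen \cite{Pe} applied it to an infinitely renormalizable quadratic
polynomial, and showed that the intersection $K_\infty$ of the little filled-in
Julia sets around the critical value has zero area.

The set $K_\infty$ is only one of the uncountably many components of the
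intersection $J_\infty$ of the cycles of little Julia sets, and it is $J_\infty$
that contains the postcritical set. The strongest general result on its area
known to us is due to Lim \cite{Lim2}. He proved that each component of
$J_\infty$ has zero area, and that $J_\infty$ has the same area as the
postcritical set. More generally he showed that if a rational map is injective on
a forward invariant subset of its Julia set, then it is conservative there. He
asked whether such a subset must have zero area \cite[\S1.4]{Lim2}.

This note answers the question affirmatively for the polynomials $z^d+c$. As a
consequence we obtain Lim's conjecture \cite[\S1.5]{Lim1} that the postcritical
set of every quadratic polynomial has zero area. Outside the infinitely
renormalizable case this was known from work of Lyubich \cite{Ly} and Shishikura
and, for indifferent cycles, of Lim \cite{Lim1}, following Cheraghi \cite{Ch}.
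In the infinitely renormalizable case it was known for robust maps
\cite[Chapter 9]{McM}. But robustness can fail and $K_\infty$ need not be a point
\cite{So}. Recall also that the Julia set itself can have positive area
\cite{BC,AL}. Moreover Biswas \cite{Bi} constructed univalent germs with
hedgehogs of positive area, so no purely local argument can succeed.

Let $f(z)=z^d+c$ with $d\ge2$. Denote its Julia set by $J$, put $c_n:=f^n(0)$,
and let $P:=\overline{\{c_n\mid n\ge1\}}$ be the postcritical set. The polynomial
is \emph{infinitely renormalizable} if there are periods $N_1<N_2<\cdots$ such
that $f^{N_k}$ has a polynomial-like restriction \cite{DH} of degree $d$ with
connected filled-in Julia set $K_k\ni c$, where $K_{k+1}\subset K_k$. In this
case the following facts are standard, see \cite{McM} and \cite[\S2.3]{Lim2}.
The little Julia sets $f^n(K_k)$, $0\le n<N_k$, lie in $J$ and meet each other at
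most in periodic points, and $f$ is injective on each of them except the last.
We set
$$
K_\infty:=\bigcap_k K_k,\qquad
J_\infty:=\bigcap_k\ \bigcup_{0\le n<N_k}f^n(K_k)\ \supset\ K_\infty\cup P .
$$

\begin{theorem}\label{main}
Let $f(z)=z^d+c$, and let $A\subset J$ be a measurable set such that
$f(A)\subset A$ and $f$ is injective on $A$. Then $\Area(A)=0$.
\end{theorem}

\begin{corollary}\label{core}
If $z^d+c$ is infinitely renormalizable, then $\Area(J_\infty)=0$.
\end{corollary}

\begin{corollary}\label{quadratic}
Every quadratic polynomial satisfies $\Area(P)=0$. Almost every point of its
Julia set is non-recurrent, and no invariant probability measure on its Julia set
is absolutely continuous with respect to area.
\end{corollary}

We shall argue by contradiction, magnifying at a density point of $A$. A version
of Ye's estimate produces iterates close to the identity at every scale
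(Section~\ref{near}). A count of critical values shows that the first returns
generate an entire vector field (Section~\ref{field}). If this field is not
affine, we find return maps which are indifferent at both ends of a cylinder,
and one critical point does not allow that (Section~\ref{bands}). The affine case
is excluded by a winding number (Section~\ref{end}).

Several ingredients have older relatives. Iterates close to the identity are
familiar from P\'erez-Marco's work on hedgehogs \cite{PM}. Lemma~\ref{doubling}
is a length--area argument of the kind used for mean valent functions. The
cylinders and their return maps come from the theory of parabolic implosion of
Douady, Lavaurs and Shishikura, see \cite{Sh}. Proposition~\ref{oneside} is in
the spirit of the estimates of Bergweiler \cite{Be} and Buff--Epstein \cite{BE}
for parabolic basins with one critical point. For Theorem~\ref{main} we use only
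classical function theory and the basic facts of polynomial iteration.

\section{Iterates close to the identity}\label{near}

Let $A$ be as in Theorem~\ref{main} and suppose that $\Area(A)>0$. Then $J$ is
connected, since otherwise $f$ is hyperbolic and $\Area(J)=0$. Let $G$ be the
Green's function of $f$. For $a\in\R$ let $\Omega_a$ be the Jordan domain
$\{G<d^{-a}\}$, and let $\mu_a$ be its hyperbolic area measure, with curvature
$-1$. In suitable Riemann coordinates $f:\Omega_{a+1}\to\Omega_a$ is
$z\mapsto z^d$. Hence $\nu_a:=\mu_{a+1}-f^*\mu_a$ is a non-negative measure on
$\Omega_{a+1}$ of mass $\kappa:=2\pi(d-1)$. By injectivity,
\begin{equation}\label{step}
\mu_{a+1}(E)=\mu_a(f(E))+\nu_a(E)\qquad\text{for measurable }E\subset A.
\end{equation}

\begin{lemma}\label{area}
Let $E\subset A$ be measurable and $n\ge1$. If every orbit segment
$x,f(x),\dots,f^{2n}(x)$ visits $E$ at most $M$ times, then
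$$
\mu_{a+n}(E)\le\mu_a(E)+3\kappa M .
$$
\end{lemma}

\begin{proof}
By injectivity no point lies in more than $M$ of the sets $f^m(E)$,
$0\le m\le2n$. The non-negative measure $\lambda:=\mu_{a+1}-\mu_a$ satisfies
$\lambda(A)\le\kappa$, by \eqref{step} and $f(A)\subset A$. (This is Ye's
cancellation.) For $n<N\le2n$, repeated use of \eqref{step} gives
\begin{align*}
\mu_a(f^N(E))&\le\mu_a(E)+\sum_{m<N}\lambda(f^m(E))\le\mu_a(E)+\kappa M,\\
\mu_{a+n}(E)&\le\mu_{a+N}(E)=\mu_a(f^N(E))+\sum_{m<N}\nu_{a+m}(f^{N-1-m}(E)).
\end{align*}
When the last sum is summed over $N$, each $m<2n$ contributes at most
$\kappa M$. So its average over $N$ is at most $2\kappa M$.
\end{proof}

We shall often pass to limits, and use the following convention. Points, radii,
integers and maps may depend on a suppressed index, and limits are taken along
one non-principal ultrafilter on the set $\mathbb N$ of indices. Assertions are
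meant for a set of indices in the ultrafilter, and \emph{fixed} means independent
of the index. Thus every real quantity has a limit in $[-\infty,\infty]$, and
every normal sequence of maps converges. What holds for all sequences of choices
holds uniformly. What holds for each fixed $L$ holds for some $L\to\infty$, by a
diagonal argument.

The \emph{zoom} with centre $y$ and unit $r\in\C^*$ is the coordinate
$w=(z-y)/r$. Once a zoom is chosen, boundedness and locally uniform convergence
refer to this coordinate. By Koebe's theorem a map $\phi$ which is univalent on
every fixed disk is \emph{asymptotically affine}:
$\phi(w')-\phi(w)=(1+o(1))\phi'(0)(w'-w)$ for bounded $w,w'$.

A zoom is \emph{full} if $\Area(B(0,L)\setminus A)\to0$ in it for every fixed
$L$. A zoom at a density point of $A$ with $r\to0$ is full. Given a full zoom and
a bounded $s\ne0$, Fubini's theorem shows that every fixed disk contains the
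centre of a full zoom with unit $s$.

\begin{lemma}\label{identity}
In every full zoom there is $j\ge1$ with $f^j\to\id$ on $\C$.
\end{lemma}

\begin{proof}
It suffices to get convergence on $B(0,1/2)$, since we can multiply the unit by
any fixed number. Suppose there is no such $j$. Moving the centre by $o(1)$, we
may assume it lies in $A$. The hyperbolic density $\rho(a)$ of $\Omega_a$ at
$w=0$ then increases continuously from $0$ to $\infty$ with $a$.

Let $a$ be such that $\lim\rho(a)\in(0,1]$. Then $(\Omega_a,0)$ converges in the
sense of Carath\'eodory to a simply connected domain $D\ne\C$ containing
$B(0,1/2)$. Let $\Gamma$ be the set of holomorphic maps $D\to D$ which are limits
of iterates $f^j$, $j\ge1$. It is a closed commutative semigroup, possibly empty,
and $\id\notin\Gamma$.

No $h\in\Gamma$ has a fixed point. An attracting one would give a fixed disk
disjoint from $J$, contrary to fullness. An indifferent one would make $\id$ a
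limit of iterates of $h$. In particular $h$ is non-constant. It is also
injective: otherwise $f^j$ would map two disjoint domains of definite size onto
one disk with bounded distortion, and by fullness it would not be injective on
$A$.

Call $W\subset D$ \emph{wandering} if $h(W)\cap W=\emptyset$ for all
$h\in\Gamma$. Since $\Gamma$ is closed and without fixed points, normality shows
that every point of $D$ has a wandering neighbourhood. For a compact wandering
set $W$ and $j\ge1$ we have
\begin{equation}\label{noreturn}
\lim\rho(a+j)=\lim\rho(a)\quad\Longrightarrow\quad f^j(W)\cap W=\emptyset .
\end{equation}
Indeed $\Omega_{a+j}$ then also converges to $D$. If $f^j(W)$ met $W$, the maps
$f^j:\Omega_{a+j}\to\Omega_a$ would converge to some $h\in\Gamma$ with
$h(W)\cap W\ne\emptyset$.

\emph{Step 1. If $\lim\rho(b)>\lim\rho(a)$, then $b-a\to\infty$, and
$\lim\rho(a+j)>\lim\rho(a)$ for some integer $j=o(b-a)$.}
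Some compact subset of $D$ is not contained in $\Omega_b$, so there is
$p\notin\Omega_b$ converging to a point of $D$. Let $W$ be a compact wandering
neighbourhood of that point. The density of $\Omega_b$ is at least
$1/(2|w-p|)$. Hence $\mu_b(A\cap W)\to\infty$ by fullness, while $\mu_a(W)$ is
bounded. By Lemma~\ref{area} some orbit segment of length $2\lceil b-a\rceil$
visits $W$ an unbounded number of times. So $b-a\to\infty$ and two of the visits
are $j=o(b-a)$ apart. Now apply \eqref{noreturn}.

\emph{Step 2. If $\rho(a)=1$, then every compact wandering set $W$ has hyperbolic
area at most $3\kappa$ in $D$.}
Fix $L>1$ and define $N$ by $\rho(a-N)=1/L$. By Step 1, $N\to\infty$. The
function $R(u):=\lim\rho(a+uN)$ is non-decreasing. If $u_0\in(-1,0)$ is a point
of continuity, then Step 1, applied to $a+u_0N$, shows that $R$ is constant on
$[u_0,\infty)$. So $R=1$ on $[0,\infty)$. By \eqref{noreturn} an orbit segment of
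length $2\lceil N\rceil$ visits $W$ at most once. Since
$\Omega_{a-N}\supset B(0,L/2)$, Lemma~\ref{area} gives for large $L$
$$
\mu_a(A\cap W)\le\mu_{a-N}(W)+3\kappa\le C_W/L^2+3\kappa .
$$
By fullness the left hand side tends to the area of $W$ in $D$, and $L$ is
arbitrary.

\emph{Step 3. There is a wandering open set of infinite hyperbolic area.}
Suppose first that some $h\in\Gamma$ is not onto. Let $W$ be an open wandering
neighbourhood of a point of $D\cap\partial h(D)$. Then $W\cap h(D)$ contains a
round disk touching $\partial h(D)$, so it has infinite area in the hyperbolic
metric of $h(D)$. Thus $h^{-1}(W)$ has infinite area in $D$, and it is wandering
by commutativity. Otherwise $\Gamma$ consists of commuting automorphisms without
fixed points. It then lies in a parabolic or hyperbolic one-parameter group and
avoids a neighbourhood of $\id$. A thin strip across the orbits of this group is
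wandering and has infinite area.

Steps 2 and 3 contradict each other.
\end{proof}

We say that an iterate \emph{returns} in a zoom if it maps some bounded point to
a bounded point. The \emph{first return time} of a full zoom is the least
$q\ge1$ with $f^q(\D)\cap\D\ne\emptyset$, where $\D=\{|w|<1\}$. Clearly $q\le j$.

\begin{lemma}\label{returns}
Consider a full zoom with centre $y$, unit $r$ and first return time $q$, and let
$f^j\to\id$ with $j\ge1$.
\begin{enumerate}[a.]
\item Each $f^n$, $0\le n\le j$, is asymptotically affine. If it returns, it
converges to a Euclidean isometry.
\item For fixed $L$ the sets $f^n(B(0,L))$, $0\le n<q$, have bounded overlap, and
boundedly many of them meet $B(0,L)$.
\item Put $y_n:=f^n(y)$ and $\lambda_n:=r\,(f^n)'(y)$ for $0\le n<j$, and read
these indices modulo $j$. If $0\le l\le j$ and $f^l\to w+\theta$, then uniformly
in $n$
$$
y_{n+l}-y_n=(\theta+o(1))\lambda_n .
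$$
All such $\theta$ lie on one real line through $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
a. The map $f^j=f^{j-n}\circ f^n$ is univalent on every fixed disk, and hence so
is $f^n$. Suppose $f^n$ returns. Then so does $f^{j-n}$, and the product of their
derivatives tends to $1$. Neither derivative has a limit of modulus less than
$1$, as this would give a fixed disk disjoint from $J$.

b. Let $I$ be the set of $n\in[0,q)$ for which $f^n(B(0,L+1))$ meets $B(0,L+1)$.
If $|I|$ were unbounded, there would be $n<n'$ in $I$ for which $f^n$ and
$f^{n'}$ converge to the same isometry. Then $f^{n'-n}\to\id$, contrary to the
definition of $q$. Next suppose that $f^n(w)=f^{n'}(w')$ with $n<n'<q$ and
$w,w'\in B(0,L)$. Applying $f^{j-n}$ gives $n'-n\in I$. So the overlap is at most
$|I|$.

c. By a.\ we have $f^{n+l}(y)-y_n=(\theta+o(1))\lambda_n$ and
$r\,(f^{n+l})'(y)\sim\lambda_n$. If $n+l=m+j$ with $m\ge0$, the same relations
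for $(m,j)$ give $f^{n+l}(y)-y_m=o(\lambda_m)$ and $\lambda_m\sim\lambda_n$. This
proves the formula. Note that $f^{j-l}\to w-\theta$. If two such numbers $\theta$
were independent over $\R$, every $y_n$ would be interior to the convex hull of
$y_0,\dots,y_{j-1}$, which is absurd.
\end{proof}

\section{The limiting vector field}\label{field}

Let $F=f^q$ with $q\ge1$. For a non-critical point $z$ of $F$, let $\delta(z)$ be
the radius of the largest disk about $F(z)$ to which the inverse branch
$F(z)\mapsto z$ extends. The branch is singular at some critical value $x$ on the
boundary of this disk. The function $\delta$ is locally Lipschitz with
$|\nabla\delta|\le|F'|$. Also $\delta\le|F-x|$ near $z$, with equality at $z$,
so $-\log\delta$ is subharmonic. Hence
$$
v:=\log\max\bigl(|F-\id|/\delta,\ |F'-1|\bigr)
$$
is subharmonic off the critical points. Put $\cN:=\{v<\log\eps_0\}$, where
$\eps_0<1/20$ is an absolute constant chosen below. By Koebe's theorem $F$ is
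univalent on $B(z,\delta(z)/8)$ for $z\in\cN$.

We shall also use the following consequence of the argument principle: an inverse
branch of a polynomial which is single valued near a circle extends to the disk
inside.

\begin{lemma}\label{flux}
There are absolute constants $\eps_0$ and $C$ such that for
$\alpha<\beta\le\log\eps_0-1$
$$
\int_\cN\delta^{-2}\dA\le Cq\qquad\text{and}\qquad
\int_{\{\alpha<v<\beta\}}|\nabla v|^2\dA\le Cq(\beta-\alpha).
$$
\end{lemma}

\begin{proof}
Let $X:=\{c_1,\dots,c_{2q}\}$. It contains the critical values of $F$ and their
images under $F$. Given $z\in\cN$, conjugate by an affine map so that $x=0$ and
$F(z)=1$. We claim that $X$ meets the annulus $\{\eps_0<|\zeta|<1/\eps_0\}$ if
$\eps_0$ is small enough.

Otherwise take counterexamples with $\eps_0\to0$, so that $z\to1$ and
$F'(z)\to1$. The component of the preimage of the annulus which contains $z$
covers it with some degree $m$. Here $m\ge2$, because the inverse branch $\gamma$
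is singular at $0$. If $m$ is bounded, then $\zeta\mapsto\gamma(\zeta^m)$ is
univalent on annuli exhausting $\C^*$ and preserves the orientation of their core
curves. Its limit is therefore affine, namely $1+m(\zeta-1)$, and
$F(0)\to(1-1/m)^m$. If $m\to\infty$, then $u\mapsto\gamma(e^u)$ is univalent on
every fixed disk. Its limit is $1+u$, and $F(0)\to1/e$. In both cases the point
$F(0)\in X$ lies in the annulus, which proves the claim.

Let $\rho_X$ be the hyperbolic density of $\C\setminus X$. Comparison with a
twice punctured plane now gives $1/\delta\le C\,\rho_X\circ F$ on $\cN$.
Moreover $F$ is injective on $\cN$. Indeed, if $F(z)=F(z')$ and
$\delta(z')\le\delta(z)$, then $|z-z'|\le2\eps_0\delta(z)$, so $z=z'$. As
$|F'|\ge1/2$ on $\cN$, and $\C\setminus X$ has area $2\pi(|X|-1)\le4\pi q$, the
first estimate follows.

Let $\chi$ be the piecewise linear function which vanishes outside
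$(\alpha,\log\eps_0)$ and equals $1$ on $[\beta,\log\eps_0-1]$. Then
$\chi\circ v\ge0$ is Lipschitz, with compact support away from the critical
points. Subharmonicity gives $\int\chi'(v)|\nabla v|^2\dA\le0$, that is,
$$
\frac1{\beta-\alpha}\int_{\{\alpha<v<\beta\}}|\nabla v|^2\dA\le
\int_{\{\log\eps_0-1<v<\log\eps_0\}}|\nabla v|^2\dA .
$$
On the last set $|\nabla v|\le C/\delta$, since $|F''|\le C/\delta$ on $\cN$ by
Koebe's theorem. So the second estimate follows from the first.
\end{proof}

\begin{lemma}\label{doubling}
Consider a full zoom with first return time $q$. Put $F:=f^q$ and
$s:=\max_{|w|\le1}|F(w)-w|$. Then $(F-\id)/s$ converges on $\C$ to an entire
function $\xi\not\equiv0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{returns}, $F$ converges to an isometry, and we may assume it is the
identity. Put $M(L):=\max_{|w|\le L}|F(w)-w|$. We must show that $M(L)/s$ is
bounded for fixed $L>1$, and we may assume $M(L)\ge10s$.

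For $0\le n<q$ regard $f^n$ as a map from the coordinate $w$ to the coordinate
$z$. It is asymptotically affine and commutes with $F$, so on every fixed disk
$$
F(f^n(w))-f^n(w)=(1+o(1))\,\lambda_n\,(F(w)-w).
$$
In particular $\delta\ge|\lambda_n|$ on $f^n(\D)$. With Cauchy's estimate this
gives $v\circ f^n\le\alpha:=\log(Cs)$ on $B(0,1/2)$. The formula also shows that
$|F'-1|\ge M(L)/2L$ somewhere in $f^n(B(0,L))$. By the maximum principle, every
circle $|w|=R$ with $L\le R\le2L$ contains a point where
$v\circ f^n\ge\beta:=\log(M(L)/2L)$. Note that $\beta\to-\infty$.

Suppose $\beta>\alpha$, and let $u$ be $v\circ f^n-\alpha$ truncated to
$[0,\beta-\alpha]$. On each of these circles
$(\beta-\alpha)^2\le C_L\int(u^2+|\nabla u|^2)|dw|$. Integrate over $R$ and use
Poincar\'e's inequality, which applies since $u=0$ on $B(0,1/2)$. We obtain
$$
(\beta-\alpha)^2\le C_L\int_{B(0,2L)}|\nabla u|^2\dA .
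$$
Now sum over $n$, using conformal invariance of the integral,
Lemma~\ref{returns}b and Lemma~\ref{flux}. This gives
$q(\beta-\alpha)^2=O(q(\beta-\alpha))$, so $\beta-\alpha$ is bounded.
\end{proof}

\section{Bands}\label{bands}

The set $A$ plays no role in this section. Let $F=f^q$, and call a zoom
\emph{adapted} if $F\to w+1$ in it.

\begin{definition}
An \emph{upper band} of period $t$, where $t/q\to\infty$, consists of an adapted
zoom and an inverse branch $g$ of $f^t$ with the following two properties. We
write $g_n:=f^{t-n}\circ g$ for $0\le n\le t$.
\begin{enumerate}[i)]
\item On some half-plane $\HH=\{\Im w>h\}$, $g$ converges to a map $\tau$ such
that $\tau(w)-w$ has period $1$ and tends to a \emph{real} number as
$\Im w\to+\infty$.
\item If $g_n$ is bounded at a point of $\HH$, then $n$ is a bounded multiple of
$q$, or $t-n=O(q)$.
\end{enumerate}
The band is \emph{critical} if there is a fixed disk to which $g$ does not extend
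from $\HH$. \emph{Lower bands} are defined in the same way with a lower
half-plane.
\end{definition}

Everything we prove for upper bands holds for lower bands by symmetry. We begin
with two observations.

First, in an adapted zoom an inverse branch $\gamma$ of an iterate, defined on
$B(w,\eps)$ with fixed $\eps<1$, omits the value $F(\gamma(w))$. If $\gamma(w)$
is bounded, this value is at distance $1+o(1)$ from it. So by Koebe's theorem
\emph{an inverse branch which is bounded at one point stays bounded when
continued along a fixed chain of disks}. In particular ii) applies to
continuations of $g_n$ as well.

Secondly, \emph{if $l\le t$ and $f^l$ converges to a translation, then it commutes
with $g$, and $g_l$ is its inverse}. Indeed for $\Im w$ large the point
$f^l(g(w))$ lies in the image of $g$, and $f^t$ maps it to $f^l(w)$. So
$f^l\circ g=g\circ f^l$, and we may apply $f^{t-l}$. In particular all $g_n$
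commute with $F$, and $g_{mq}=F^{-m}$ for fixed $m$.

\begin{lemma}\label{transport}
Let $g$ be a critical upper band in a zoom $Z$, and let $Z'$ be an adapted zoom.
If $g_n$, as a map from $Z$ to $Z'$, has a finite limit on $\HH$, then
$g':=g_n\circ g\circ g_n^{-1}$ is a critical upper band of the same period in
$Z'$.
\end{lemma}

\begin{proof}
The limit $\Phi$ commutes with $w+1$, so it is non-constant and univalent. It
descends by $e^{2\pi iw}$ to a univalent map of a punctured disk, which extends
with a simple zero. So $\Phi(w)-w$ has a finite limit as $\Im w\to+\infty$, and
i) holds for the inverse branch $g'$ of $f^t$.

If $g'_m$ is bounded, its limit has the same form. For $\Im w$ large we then have
$g'_m(g_n(w))=g_n(w')$ with $w'$ bounded. Applying $f^n$ gives $g_m(w)=w'$. So
ii) holds for $g'$.

Finally suppose $g'$ extends to every fixed disk. Then so does
$\phi:=f^n\circ g'=g\circ g_n^{-1}$, and both $g'$ and $\phi:Z'\to Z$ converge to
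translations. Hence $g=\phi\circ g'\circ\phi^{-1}$ is not critical.
\end{proof}

\begin{lemma}\label{sparse}
If there is a critical upper band of period $t$, then there is one in whose zoom
each fixed disk contains $c_l$ for only boundedly many $l\le t$.
\end{lemma}

\begin{proof}
Fix a large $R$ and a point $w_*$ with $B(w_*,2R)\subset\HH$. Put
$$
B:=B(w_*,1/4),\qquad z_n:=g_n(w_*),\qquad
\eps_n:=|F(z_n)-z_n|/\delta(z_n).
$$
Since $F\circ g_n=g_n\circ F$, Koebe's theorem shows that $|F-\id|/\delta$ and
$|F'-1|$ are $O(1/R)$ on $g_n(B)$. So $g_n(B)\subset\cN$, and the integral of
$\delta^{-2}$ over $g_n(B)$ is comparable to $\eps_n^2$.

The sets $g_n(B)$, $1\le n\le t/2$, are disjoint. For if $g_n(B)$ meets
$g_{n'}(B)$ with $n<n'$, then $g_{n'-n}(B)$ meets $B$. By ii) we get
$g_{n'-n}=F^{-m}$ with $m\ge1$ bounded, which is impossible. Hence
$\sum_{1\le n\le t/2}\eps_n^2=O(q)$ by Lemma~\ref{flux}. Apply the
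Hardy--Littlewood maximal inequality in each residue class modulo $q$. It
provides $n\in(t/4,t/2]$ such that
\begin{equation}\label{maximal}
\sum_{m=0}^{M}\eps_{n-mq}^2=O(Mq/t)\qquad\text{for all }1\le M\le t/4q .
\end{equation}

Let $1\le M=o(t/q)$, so that this sum tends to $0$. Put $x_m:=F^m(z_n)=z_{n-mq}$.
For $m\le M$ let $Z_m$ be the zoom with centre $x_m$ and unit $x_{m+1}-x_m$. As a
map into $Z_m$, the branch $g_{n-mq}$ converges on $\HH$ to a univalent map
$\Phi$. In $Z_m$ the map $F$ is univalent on the disk of radius
$1/(8\eps_{n-mq})$. So it converges to an affine map which sends $0$ to $1$ and
$\Phi(w)$ to $\Phi(w+1)$. By Koebe's theorem $\Phi'(w+1)/\Phi'(w)\to1$ as
$\Im w\to+\infty$. Thus $Z_m$ is adapted.

Let $\sigma_m$ be the M\"obius coordinate which sends $x_m,x_{m+1},x_{m+2}$ to
$0,1,2$. It differs from $Z_m$ by $o(1)$ on fixed disks. The map
$\sigma_{m+1}\circ F\circ\sigma_m^{-1}$ fixes $0,1,2$, and on each fixed disk its
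Schwarzian derivative is $O(\eps_{n-mq}^2)$. So it equals
$\id+O(\eps_{n-mq}^2)$ there. Composing these maps and using \eqref{maximal}, we
find that $F^M$ is univalent on every fixed disk of $Z_0$. Hence so is $f^l$ for
every $l=o(t)$.

Move the band to $Z_0$ by Lemma~\ref{transport}. Suppose $l=o(t)$ and $f^l$
returns. Being asymptotically affine and commuting with $F$, it converges to a
translation. Then $g_l$ is bounded, so $l$ is a bounded multiple of $q$. Now if a
fixed disk were visited an unbounded number of times by $c_1,\dots,c_t$, then an
unbounded number of these visits would fall in a time interval of length $o(t)$.
Their time differences cannot all be bounded multiples of $q$.
\end{proof}

The next lemma is where we need that $f$ has only one critical point.

\begin{lemma}\label{one}
If there is a critical upper band, then there is $l$ with $l/q\to\infty$ and the
following property. Whenever $k\le l$ and $k/q\to\infty$, the zoom with centre
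$c_k$ and unit $c_{k+q}-c_k$ carries a critical upper band whose branch continues
along every fixed path in $\C\setminus\Z$.
\end{lemma}

\begin{proof}
Take the band of Lemma~\ref{sparse}. The finite limits of the points $c_l$,
$1\le l\le t$, form a locally finite set $X$, and $g$ continues along every fixed
path from $\HH$ in $\C\setminus X$.

Let $x\in X$, and fix $\Delta=B(x,2\eps)$ with $\eps<1/4$ and
$\overline\Delta\cap X=\{x\}$. Continue $g$ along a fixed path to a point $y$
with $|y-x|=\eps$. Let $\Delta_n$ be the component of $f^{-n}(\Delta)$ which
contains $g_n(y)$. Call $l\in[1,t]$ \emph{active} if $\Delta_l$ contains the
critical point for some choice of $x$ and of the path. In that case $c_l\to x$.
If no $l\le n$ is active, then $g_n$ continues over all points of $X$, and so
extends to every fixed disk. Since the band is critical, an active index exists.
Every active $l$ satisfies $l/q\to\infty$, because $g_{mq}=F^{-m}$ extends to
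every fixed disk when $m$ is fixed.

Let $l\le l'$ be active. Put $n:=l'-l$, and use the disk and the path belonging
to $l'$. Then $c_l\in f^l(\Delta_{l'})=\Delta_n$. Let $\phi:\D\to\Delta_n$ be a
Riemann map with $\phi(0)=c_l$. It omits $F(c_l)$, since $f^n(F(c_l))\to x+1$. As
$c_l$ and $F(c_l)$ are bounded, $\phi$ is locally bounded. By Lemma~\ref{sparse}
the map $f^n:\Delta_n\to\Delta$ has bounded degree. Its critical values and
$f^n(c_l)$ tend to $x$. So the preimage of $\{\eps<|w-x|<2\eps\}$ is an annulus of
definite modulus which separates $c_l$ and $g_n(y)$ from $\partial\Delta_n$.
Hence $g_n(y)$ is bounded. Since $t-n\ge l$, property ii) shows that $l'-l$ is a
bounded multiple of $q$.

Now choose an active $l$ and let $x:=\lim c_l$. We have shown that all active
indices have the form $l+mq$ with $m$ bounded. So $g$ continues along every fixed
path avoiding $x+\Z$. If $k\le l$ and $k/q\to\infty$, then all active indices
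exceed $l-k$. Thus $g_{l-k}$ extends to every fixed disk and is asymptotically
affine. It commutes with $F$ and sends $c_l$ to $c_k$. So the zoom at $c_k$ is
adapted, and $g_{l-k}\to w-x$ as a map into it. Lemma~\ref{transport} completes
the proof.
\end{proof}

\begin{proposition}\label{oneside}
The map $F$ cannot have both a critical upper band and a critical lower band.
\end{proposition}

\begin{proof}
Suppose it has both, and apply Lemma~\ref{one} with $k$ the smaller of the two
numbers $l$. We obtain in one zoom critical bands $g^+$ and $g^-$, of periods
$t^+$ and $t^-$. They converge to univalent maps $\tau^+$ and $\tau^-$ on
$$
S^+:=\C\setminus\bigl(\Z-i[0,\infty)\bigr)\qquad\text{and}\qquad
S^-:=\{\Im w<0\}
$$
respectively. Pass to the coordinate $u=e^{2\pi iw}$. Then $\tau^+$ becomes a
univalent map of $\C\setminus[1,\infty)$ fixing $0$, and $\tau^-$ becomes a
univalent map of $\{|u|>1\}$ fixing $\infty$. By i) both multipliers have modulus
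$1$. The image of the first map has conformal radius $4$, and hence area at least
$16\pi$. By the area theorem the second map omits a set of area at most $\pi$. So
the images meet. It follows that $g^+(w^+)=g^-(w^-)$ for some points $w^\pm$
converging in $S^\pm$.

Suppose $t^+\ge t^-$; the other case is treated in the same way. Then
$g^+_{t^+-t^-}(w^+)=w^-$ is bounded. By ii), $t^+-t^-=mq$ with $m$ bounded, and
$w^+=F^m(w^-)$. So $g^+\circ F^m$ and $g^-$ are inverse branches of $f^{t^-}$
which agree at $w^-$. They agree on one component of $S^+\cap S^-$, and on all
components because they commute with $F$. Hence they define a single valued
branch on every compact subset of $S^+\cup S^-=\C\setminus\Z$. This branch
extends over the integers by the argument principle, so the bands are not
critical.
\end{proof}

\section{Zero area}\label{end}

\begin{lemma}\label{affine}
The function $\xi$ of Lemma~\ref{doubling} is affine.
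\end{lemma}

\begin{proof}
We may assume $F\to\id$, so that $s\to0$. Fix $p$ with $\xi(p)\ne0$, and let
$\Psi$ solve $\Psi'=\xi(\Psi)$ with $\Psi(0)=p$. We shall show that $\Psi$
continues along the whole negative real axis. Then the flow of $\xi$ in negative
time consists of injective entire maps. These are affine, and hence so is $\xi$.

\emph{A flow box.} By Lemma~\ref{returns} boundedly many $f^n$ with $0<n<q$ map
$B(p,1)$ to a set meeting it. Their limits are isometries other than $\id$. They
preserve the vector field $\xi$, so they do not fix $p$. Thus $p$ has a fixed
neighbourhood $V$ with
\begin{equation}\label{box}
f^n(V)\cap V=\emptyset\qquad\text{for }0<n<q.
\end{equation}
For $H:=\eta/s$ with $\eta>0$ small and fixed, there is a univalent map
$\psi:B(0,100H)\to V$ such that
$$
F(\psi(\zeta))=\psi(\zeta+1),\qquad \psi(u/s)\to\Psi(u).
$$
This is the usual construction of a Fatou coordinate. In the coordinate
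$\Psi^{-1}/s$ we have $F(\zeta)=\zeta+1+o(1)$ and $F'=1+o(s)$. Extend the map
$x+iy\mapsto(1-x)iy+xF(iy)$, $0\le x\le1$, by the functional equation. The result
has derivative $\id+o(1)$ on a disk of radius comparable to $1/s$. Its Beltrami
coefficient is $o(1)$ and has period $1$, and straightening it on $\C/\Z$ gives
$\psi$.

\emph{A closed orbit.} Choose $a\in B(2iH,H)$ such that the zoom with centre
$\psi(a)$ and unit $\psi'(a)$ is full. This zoom is adapted. Let $t\ge1$ be least
with $f^t(\psi(a))\in\psi(B(a,2/3))$. It exists and is at most the number $j$
which Lemma~\ref{identity} gives for this zoom. Writing $t=mq+n$ with $0\le n<q$,
we see from \eqref{box} that $t\ge50Hq$.

Suppose $n\le t$ and $f^n$ returns in this zoom. Its limit is an isometry
commuting with $w+1$, hence a translation $w+\theta$. By Lemma~\ref{returns}c,
$\theta$ is real. If $m$ is an integer nearest to $\theta$, then $f^{|n-mq|}$
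converges to a translation by at most $1/2$. So $n=mq$ or $|n-mq|\ge t$. We have
shown:
\begin{equation}\label{closed}
\theta\in\R,\quad\text{and $n$ is a bounded multiple of $q$ or }t-n=O(q).
\end{equation}

\emph{Continuation downwards.} Fix an integer $N\ge2$. The map $f^{Nt}$ converges
to a translation in the zoom at $\psi(a)$. Using its local inverse, define
$\varphi_n:=f^{Nt-n}\circ f^{-Nt}\circ\psi$ for $0\le n\le Nt$ on $B(a,2K)$,
where $K\to\infty$ slowly and $K\le H$. Then
\begin{equation}\label{relations}
f^n\circ\varphi_n=\psi,\qquad \varphi_n(\zeta+1)=F(\varphi_n(\zeta)),\qquad
\varphi_n(\zeta-1)=\varphi_{n+q}(\zeta).
\end{equation}
Let $h\ge-H$ be least such that $\varphi_{Nt}$, and hence every $\varphi_n$,
continues to the rectangle
$$
|\Re(\zeta-a)|<1,\qquad h<\Im\zeta<\Im a+K .
$$
By \eqref{relations} the maps $\varphi_n$ with $n\le(N-1)t$ continue univalently
to
$$
Q:=\{|\Re\zeta|<10H,\ h<\Im\zeta<\Im a+K\}.
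$$

Suppose that $h=-H$ for every fixed $N$. The maps $\varphi_{mq}$ then continue
$\psi$ along $[-(N-1)H,0]$, univalently on each disk of radius $H$ centred at an
integer of this segment. By Koebe's theorem $\psi(u/s)$ stays locally bounded
along $[-(N-1)\eta,0]$, and its limit continues $\Psi$, as required.

Otherwise $h>-H$ for some fixed $N$, and $\varphi_{Nt}$ has a singular point $b$
on the bottom side of its rectangle. We claim that $g:=\varphi_t\circ\psi^{-1}$
is a critical upper band in the zoom with centre $\psi(b)$ and unit $\psi'(b)$.

Put $\ell(\zeta):=\dist(\zeta,\partial Q)$ and
$Q':=\{\zeta\in Q\mid|\Re\zeta|<2H,\ \ell(\zeta)>2\}$. Let $n\le t$, and suppose
that $\chi:=\psi^{-1}\circ\varphi_n$ is defined at some $\zeta\in Q'$ with
$|\chi(\zeta)-\zeta|\le H$. Since $\varphi_n(\zeta+1)=\psi(\chi(\zeta)+1)$,
Koebe's theorem shows that $|\chi'(\zeta)|$ is comparable to $1$. It shows
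further that $\chi$ is defined and univalent within a distance comparable to
$\ell(\zeta)$ from $[\zeta,\zeta+1]$, and that $|\chi'''|\le C/\ell^2$ on this
segment. As $\chi-\id$ has period $1$, we get $|\chi'-1|\le C/\ell^2$. This bound
is integrable along vertical lines. So if $\chi-\id$ is bounded at one point of
$Q'$, then $\chi$ is defined on all of $Q'$, and
\begin{equation}\label{rigid}
\chi(\zeta)-\zeta=\chi(a)-a+O(1/\ell(\zeta))+o(1).
\end{equation}

For $n=t$, \eqref{closed} and \eqref{rigid} give property i) of a band. If $g_n$
is bounded near $b$, then \eqref{rigid} shows that $f^n$ returns in the zoom at
$\psi(a)$, so \eqref{closed} gives ii). If $g$ extended to every fixed disk, it
would converge to a translation, and $g^N\circ\psi$ would continue $\varphi_{Nt}$
over $b$. This proves the claim.

Thus either $\Psi$ continues along the negative real axis, or $F$ has a critical
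upper band. Starting from $a\in B(-2iH,H)$ and continuing upwards, we get the
same alternative with a lower band. Proposition~\ref{oneside} completes the
proof.
\end{proof}

Fix a density point $z_0\in A$ of $A$ which is not periodic. Let $q(r)$ be the
least $q\ge1$ for which $f^q(B(z_0,r))$ meets $B(z_0,r)$. This is finite since
$z_0\in J$. It is non-increasing in $r$, and it tends to $\infty$ as $r\to0$.

\begin{lemma}\label{constant}
In every zoom with centre $z_0$ and unit $r\to0$, $r>0$, the function $\xi$ is
constant.
\end{lemma}

\begin{proof}
Otherwise $\xi$ has exactly one zero. By Hurwitz's theorem $f^{q(r)}$ then has
exactly one bounded fixed point $\gamma$. Let $p$ be its minimal period under
$f$, and put $r_1:=\max(r,2|\gamma-z_0|)=O(r)$. Clearly $q(r_1)\le p$. By
Lemma~\ref{returns}, $f^{q(r_1)}$ converges to an isometry. It commutes with
$f^{q(r)}$, so it fixes $\gamma$. Hence $q(r_1)=p$, and $p\to\infty$.

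Choose $r_2\ge r_1$ with $q(2r_2)<q(r_2)=p$. Then $r_2\to0$. In the zoom with
unit $r_2$ the limiting function is again affine and not identically zero, so
$\gamma$ is the only bounded fixed point of $f^p$. As before $f^{q(2r_2)}$ fixes
$\gamma$, which contradicts the minimality of $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $r_0\to0$. A disk contained in the filled-in Julia set is disjoint from $A$.
So if it is centred in $\overline{B(z_0,r_0)}$, its radius is $o(r_0)$. Hence we
can choose $\Omega=\Omega_a$ with $a$ so large that
$R(z):=\dist(z,\C\setminus\Omega)$ is less than $r_0/40$ on $B(z_0,r_0)$.

Start at $x=z_0$. As long as there is $x'\in B(x,20R(x))$ with $R(x')>2R(x)$,
replace $x$ by $x'$. The inequality $|x-z_0|\le20R(x)$ is preserved. So we stay
in $B(z_0,r_0)$, and the process stops. With $r:=R(x)\to0$ we then have
$$
|x-z_0|\le20r,\qquad B(x,r)\subset\Omega,\qquad R\le2r\ \text{ on }B(x,20r).
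$$

Let $q:=q(r/100)$ and $F:=f^q$. By Lemma~\ref{constant} there is $s\in\C^*$ with
$|s|\le r/40$ such that
\begin{equation}\label{parallel}
F(z)-z=(1+o(1))\,s\qquad\text{whenever }z-z_0=O(r).
\end{equation}
Choose $y\in B(x,r/10)$ such that the zoom with centre $y$ and unit $s$ is full,
and let $f^j\to\id$ in it. We have $j\ge q$. For otherwise Lemma~\ref{returns}a
would give $f^j\to\id$ also in the zoom at $z_0$ with unit $r/100$, contrary to
the definition of $q$.

With the notation of Lemma~\ref{returns}c for the zoom at $y$, the oriented
segments
$$
e_n:=[y_n,y_{n+q}],\qquad n\in\Z/j\Z,
$$
form a cycle. The segment $e_n$ has edge vector $(1+o(1))\lambda_n$ and lies in
$f^n(B(y,2|s|))$. This set lies in $\Omega$, because
$f^j(B(y,2|s|))\subset B(x,r)$ and $f^{-1}(\Omega)\subset\Omega$. As $\Omega$ is
simply connected, the cycle has winding number $0$ about every point outside
$\Omega$.

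Suppose $e_n$ meets $B(x,20r)$ in a point $f^n(z)$ with $z\in B(y,2|s|)$. Then
$$
F(f^n(z))-f^n(z)=f^n(F(z))-f^n(z)=(1+o(1))\lambda_n,
$$
so $\lambda_n\sim s$ by \eqref{parallel}. Thus all edges which meet $B(x,20r)$
point asymptotically in the direction of $s$.

Choose points $p^\pm\notin\Omega$ within $2r$ of $x\pm10\,i\,r\,s/|s|$. Join
$p^-$ to $p^+$ by two segments through the midpoint of $e_0$, perturbed slightly
to avoid the vertices. This path crosses $e_0$, and all its crossings with the
cycle have the same sign. So the winding numbers about $p^-$ and $p^+$ differ.
This contradiction shows that $\Area(A)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{core}]
Let $Y$ be the countable set of eventually periodic points. Let $A$ be the set of
$x\in J_\infty\setminus Y$ with $f^n(x)\notin K_\infty$ for all $n\ge1$. Then
$f(A)\subset A$. Suppose $x\ne x'$ in $A$ have the same image. At each level this
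image lies in only one little Julia set, so $x$ and $x'$ lie in a common one.
Since $f$ is not injective on it, $f(x)\in K_k$ for all $k$, which is excluded.
So $\Area(A)=0$ by Theorem~\ref{main}.

For $n\ge1$ the set $f^n(K_\infty)\cap K_\infty$ consists of periodic points, so
$K_\infty\subset A\cup Y$ has zero area. Finally $J_\infty$ is covered by $A$,
$Y$ and the sets $f^{-n}(K_\infty)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{quadratic}]
The infinitely renormalizable case is contained in Corollary~\ref{core}. If $f$
has an indifferent fixed point, then $\Area(P)=0$ by \cite[Theorem A]{Lim1}, and
this extends to indifferent cycles by straightening \cite[\S1.5]{Lim1}. If $f$
has an attracting cycle, then $P$ is countable, as it is when the critical point
escapes. In the remaining case $P\subset J$, and $\Area(J)=0$ by \cite{Ly}.

By \cite[Theorem 3.9]{McM}, $\dist(f^n(z),P)\to0$ for almost every $z\in J$. So
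almost every recurrent point of $J$ lies in the null set $P$. The last assertion
follows from Poincar\'e's recurrence theorem.
\end{proof}

\begin{remark}
Theorem~\ref{main} also applies to the intersection of $J$ with any hedgehog of
$z^d+c$, for every degree and rotation number. We do not settle Lim's question
for maps with several critical points, since Lemma~\ref{one} needs all
singularities to come from one critical orbit. Nor does Corollary~\ref{quadratic}
exclude invariant line fields. It shows that such a field would have to live on
points whose orbits approach $P$ and never enter it.
\end{remark}

\end{document}
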